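\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\w}{\wedge}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dc}{\mathrm{d}^{\mathrm{c}}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\T}{\mathbb{T}}
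\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Pol}{\mathrm{P}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\F}{\mathbf{F}}

\title[The Calabi problem on symplectic manifolds]{The Calabi problem on symplectic manifolds\\ and weighted stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C25, 53C15, 53D20, 32Q26}
\keywords{Extremal almost K\"ahler metrics, Chern--Ricci form, weighted K-stability, K-contact manifolds}

\begin{document}

\begin{abstract}
We solve the existence problem for extremal metrics in almost K\"ahler geometry. On a compact symplectic manifold of dimension at least four, every closed two-form representing the first Chern class is the Chern--Ricci form of a compatible almost complex structure. In particular, metrics of constant Hermitian scalar curvature always exist. Given a Hamiltonian torus action and arbitrary weights, an invariant weighted extremal structure exists if and only if an explicit functional is uniformly positive on the convex functions of the moment polytope. We give an application to K-contact manifolds.
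\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Calabi's extremal K\"ahler metrics \cite{Cal82} do not always exist, and neither do the weighted extremal metrics of Lahdili \cite{Lah19}, which include extremal Sasaki structures \cite{AC21}. On a polarized manifold, their existence is now known to be equivalent to uniform weighted K-stability \cite{CC21,BJ25,Tru26}. The last restriction on the weight in this correspondence was removed by Jubert and Pan \cite{JP26}. The condition involves all equivariant degenerations of the complex manifold, and it can seldom be checked.

\smallskip
The equation itself makes no use of integrability. Let $(M,\om)$ be a compact connected symplectic manifold of dimension $2n$, and let $\CJ$ be the space of smooth $\om$-compatible almost complex structures. The Chern connection of $J\in\CJ$ has a closed \emph{Chern--Ricci form} $\Ric(J)$, which we normalize to represent $4\pi c_1(M)$. Its trace $\Scal(J)$ is the \emph{Hermitian scalar curvature}. Donaldson \cite{Don97}, extending work of Fujiki \cite{Fuj92}, showed that $\Scal$ is a moment map for the action of the Hamiltonian group on all of $\CJ$. Calabi's problem thus makes sense on every symplectic manifold: is there a $J\in\CJ$ with $\Scal(J)$ constant, or with $\Ric(J)$ proportional to $\om$, and what happens when a symmetry is imposed? We refer to \cite{AD03,Lej10a,DV19,LU20} for these questions.

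\smallskip
Non-integrable solutions have been obtained by deforming K\"ahler ones \cite{Lej10b}, by gluing \cite{Ver20}, on homogeneous spaces \cite{DV19}, and on ruled and toric manifolds \cite{ACGT11,Don02,Leg19}. Obstructions are known for structures invariant under a torus \cite{Don02,Lej10a,KL20}. We know of no earlier general existence theorem. In this article we answer the questions above, and thereby identify the part of K-stability that remains an obstruction when integrability is dropped.

\subsection*{Main results}
Without symmetry there is no obstruction. The following is a symplectic counterpart of Yau's theorem \cite{Yau78}.

\begin{bigthm}\label{t:A}
Let $(M,\om)$ be a compact symplectic manifold of dimension $2n\geq4$, and let $\rho$ be a closed two-form representing $4\pi c_1(M)$. Then the smooth solutions $J\in\CJ$ of
\[
\Ric(J)=\rho
\]
form a $C^0$-dense subset of $\CJ$.
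\end{bigthm}

\begin{bigcor}\label{c:B}
Every compact symplectic manifold of dimension at least four carries a compatible almost K\"ahler metric of constant Hermitian scalar curvature. If $4\pi c_1(M)=\kappa[\om]$ for some $\kappa\in\BR$, it carries one with $\Ric(J)=\kappa\om$.
\end{bigcor}

The second statement applies, for instance, to every Fano manifold with an anticanonical K\"ahler form, whether or not it is K-stable.

\subsubsection*{Weighted Yau--Tian--Donaldson correspondence}
Suppose that a torus $\T$ acts effectively on $(M,\om)$, with moment map $m:M\to\ft^\vee$ and moment polytope $\Pol$. Let $\CJ^\T\subset\CJ$ consist of the invariant structures, and let $v>0$ and $w$ be smooth functions on $\Pol$. Lahdili's weighted scalar curvature $\Scal_v(J)$ is defined for every $J\in\CJ^\T$; see \eqref{eq:scalv}. For $f\in C^\infty(\Pol)$, put
\begin{equation}\label{eq:F}
\F_{v,w}(f):=\frac{\dd}{\dd t}\Big|_{t=0}\int_M (fv)(m+t\,m_{\Ric})\,\bigl(\om+t\Ric(J)\bigr)^n-\int_M(fw)(m)\,\om^n ,
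\end{equation}
where $m_{\Ric}=-\Delta_Jm$ is the natural moment map of $\Ric(J)$. This number does not depend on $J$. Its first term is the derivative of the Duistermaat--Heckman measure in the direction of the equivariant first Chern class. On a toric manifold, $\F_{v,w}$ is the weighted form of Donaldson's functional \cite{Don02}.

\begin{bigthm}\label{t:C}
Let $2n\geq4$. For any smooth weights $v>0$ and $w$, the following are equivalent.
\begin{itemize}
\item There exists $J\in\CJ^\T$ with $\Scal_v(J)=w(m)$.
\item There is a constant $\delta>0$ such that
\begin{equation}\label{eq:stable}
\F_{v,w}(f)\geq\delta\inf_{\ell\ \mathrm{affine}}\int_M|f-\ell|(m)\,\om^n
\end{equation}
for every smooth convex function $f$ on $\Pol$.
\end{itemize}
\end{bigthm}

Weighted extremal structures correspond to $w=\ell^{\mathrm{ext}}w_0$, where $w_0>0$ and the affine function $\ell^{\mathrm{ext}}$ is chosen so that $\F_{v,w}$ vanishes on affine functions. For toric manifolds, a criterion of this form was available through K\"ahler geometry \cite{Don02,Leg19,CC21}. Theorem~\ref{t:C} holds for tori of any dimension, and $M$ need not admit a K\"ahler structure. For a circle action it reduces to the positivity of one explicit function on an interval (Corollary~\ref{c:circle}).

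\subsubsection*{Applications to K-contact manifolds}
K-contact structures are the non-integrable version of Sasaki structures, and extremal ones were introduced in \cite{LU15}. As in \cite{JP26}, consider a compact contact manifold $N$ with an action of a torus $\widehat\T$ whose Lie algebra contains a regular Reeb field, and let $(M,\om,\T)$ be the quotient by that field. Any other Reeb field $\xi$ in this Lie algebra, possibly irregular, corresponds to a positive affine function $\ell$ on $\Pol$.

\begin{bigcor}\label{c:D}
Let $\dim N=2n+1\geq5$. There is a $\widehat\T$-invariant extremal K-contact structure on $N$ with Reeb field $\xi$ if and only if \eqref{eq:stable} holds for $v=\ell^{-n-1}$ and $w=\ell^{\mathrm{ext}}\ell^{-n-3}$.
\end{bigcor}

\subsubsection*{Method}
Let $J$ oscillate with frequency $\lambda$ and amplitude $\lambda^{-1/2}$ along a small ellipse of complex structures. If the oscillation takes place in a complex line orthogonal to the gradient of its phase $\theta$, the linear effect on the Chern connection is negligible. The quadratic effect is the area swept out, and it adds a prescribed form $u\,\dd\theta$ to the connection. Such corrugations, and their superposition at increasing frequencies, go back to Nash \cite{Nas54}; see \cite{Gro86} for the general theory and \cite{Loh95} for flexibility of Riemannian curvature. Here a corrugation is a pointwise operation on $J$, and its error involves only first derivatives of $J$. This lets us remove the error exactly with one elliptic fixed point argument, and the solution is smooth.

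Invariant corrugations can change $\Scal_v$ by any function with zero average on the fibres of $m$. The averages satisfy a linear equation on $\Pol$, which we solve by convex duality. A duality of this kind for semistable polytopes appears in \cite{Sze06}.

\begin{rmk*}
The solutions we construct are far from unique, and in general they are not integrable. No claim is made about the existence of K\"ahler metrics.
\end{rmk*}

\subsection*{Organization of the article}
\begin{itemize}
\item Section~\ref{s:pre} collects the variation formulas and the facts about torus actions that we need.
\item Section~\ref{s:corr} contains the corrugation argument and proves Theorem~\ref{t:A} and Corollary~\ref{c:B}.
\item Section~\ref{s:ytd} proves Theorem~\ref{t:C}.
\item Section~\ref{s:app} treats circle actions and proves Corollary~\ref{c:D}.
\end{itemize}

\section{Preliminaries}\label{s:pre}
Throughout, $2n\geq4$ and $\T$ may be trivial. For $J\in\CJ$ we set $g_J=\om(\cdot,J\cdot)$ and $\dc_Jh=-\dd h\circ J$. Divergences are taken with respect to $\om^n$, and $\Delta_J=\dv\nabla$. We write $\tr_\om\rho=n\rho\w\om^{n-1}/\om^n$. The Hamiltonian vector field of $h$ is $X_h=J\nabla h$, so that $\iota_{X_h}\om=-\dd h$ and
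\begin{equation}\label{eq:ham}
n\,\dd h\w b\w\om^{n-1}=b(X_h)\,\om^n
\end{equation}
for every one-form $b$.

We fix a basis $(\xi_i)$ of $\ft$, with Hamiltonians $m^i$, and sum over repeated indices. A function $f$ on $\Pol$ is identified with $f\circ m$, and $f_i$, $f_{ij}$ denote its partial derivatives. For $J\in\CJ^\T$ we put $G^J_{ij}=g_J(\xi_i,\xi_j)$.

\subsection{The Chern--Ricci form}
A unitary coframe for $J$ consists of $(1,0)$-forms $\phi^j$ with $\om=\frac\ii2\sum\phi^j\w\bar\phi^j$. We call $\Om=\phi^1\w\dots\w\phi^n$ a unit form. Then $\Om\w\bar\Om$ is a fixed multiple of $\om^n$. For an $n$-form $\Psi$, set $\langle\Psi,\Om\rangle=\Psi\w\bar\Om/\Om\w\bar\Om$.

The Chern connection is the Hermitian connection whose torsion has no $(1,1)$-part. It satisfies $\nabla\Om=\frac\ii2\alpha\otimes\Om$, where the real one-form $\alpha$ is determined by
\[
(\dd\Om)^{n,1}=\tfrac\ii2\,\alpha\w\Om .
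\]
We set $\Ric(J)=\dd\alpha$ and $\Scal(J)=\tr_\om\Ric(J)$. If $J$ is integrable, $\Scal(J)$ is the Riemannian scalar curvature.

For $Z$ of type $(1,0)$ we have $\langle\CL_{\bar Z}\Om,\Om\rangle=\frac\ii2\alpha(\bar Z)$. Differentiating $\Om\w\bar\Om$ along $Z$ then gives $\langle\CL_Z\Om,\Om\rangle=\dv Z+\frac\ii2\alpha(Z)$. Adding the two, we obtain for every real vector field $X$
\begin{equation}\label{eq:alpha}
\alpha(X)=2\Imag\langle\CL_X\Om,\Om\rangle+\dv(JX).
\end{equation}

Let $J'\in\CJ$ be a second structure. Since $T^{1,0}_J$ and $T^{0,1}_{J'}$ are transverse, there is a unique unit form $\Om'$ for $J'$ with $\langle\Om',\Om\rangle>0$. A change of phase in $\Om$ produces the same change in $\Om'$. Hence $\beta(J,J'):=\alpha'-\alpha$ is a globally defined one-form, and
\begin{equation}\label{eq:ric}
\Ric(J')-\Ric(J)=\dd\beta(J,J').
\end{equation}
By \eqref{eq:alpha}, $\beta(J,J')$ is a smooth function of the one-jets of $J$ and $J'$, affine in their first derivatives.

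\subsection{Weighted scalar curvature}
For $J\in\CJ^\T$, Lahdili's formula \cite{Lah19} reads
\begin{equation}\label{eq:scalv}
\Scal_v(J)=v\Scal(J)-v_i\,\Delta_Jm^i-\Delta_Jv .
\end{equation}
Let $\dv_v$ be the divergence with respect to $v\om^n$. For a one-form $b$ and a vector field $X$, set
\[
(b,X)=\int_Mb(X)\,v\om^n,\qquad \Lambda_vb=\frac{n\,\dd(vb)\w\om^{n-1}}{\om^n}.
\]
We say that $b$ is \emph{orthogonal to $\ft$} if $(b,\xi)=0$ for all $\xi\in\ft$. From \eqref{eq:ham} we get
\begin{equation}\label{eq:Lambda}
\Lambda_vb=v\tr_\om\dd b+v_i\,b(\xi_i),\qquad
\int_Mh\,\Lambda_vb\,\om^n=-(b,X_h),\qquad
\Lambda_v\dc_Jh=v\dv_v\nabla h .
\end{equation}
Finally, put
\[
\beta_v(J,J')=\beta(J,J')+\dd\log v\circ(J'-J).
\]
This amounts to replacing $\dv$ by $\dv_v$ in \eqref{eq:alpha}.

The tangent space $T_J\CJ$ consists of the $g_J$-symmetric endomorphisms $A$ with $AJ=-JA$. Part (iii) below is the variation formula behind Donaldson's moment map; compare \cite{Don97,GST20}.

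\begin{lem}\label{l:var}
Let $J,J'\in\CJ^\T$.
\begin{enumerate}
\item For $\xi\in\ft$, we have $\beta_v(J,J')(\xi)=\dv_v((J'-J)\xi)$. In particular, $\beta_v(J,J')$ is orthogonal to $\ft$.
\item $\Scal_v(J')-\Scal_v(J)=\Lambda_v\beta_v(J,J')$.
\item The linearization of $J'\mapsto\beta_v(J,J')$ at $J'=J$ is the operator $D$ given by
\[
(DA)(X)=\dv_v(AX)+\tfrac12\tr(AJ\CL_XJ).
\]
\end{enumerate}
\end{lem}

\begin{proof}
By invariance, $\CL_\xi\Om=\ii c\,\Om$ for a real function $c$, and then $\CL_\xi\Om'=\ii c\,\Om'$. So (i) follows from \eqref{eq:alpha}.

We have $-\Delta_Jm^i=\dv(J\xi_i)$ and $-\Delta_Jv=\Lambda_v(\dd\log v\circ J)$. Thus (ii) follows from \eqref{eq:ric}, \eqref{eq:Lambda} and (i) with weight $1$.

For (iii), let $B=\CL_XJ$, and let endomorphisms act on forms as derivations. Differentiating $\phi\circ J=\ii\phi$ for $(1,0)$-forms $\phi$ gives $\dot\Om=-\frac\ii2A\cdot\Om$ and $(\CL_X\Om)^{n-1,1}=-\frac\ii2B\cdot\Om$. Moreover, $(A\cdot\Om)\w(B\cdot\bar\Om)=-\tr_\BC(AB)\,\Om\w\bar\Om$. Since $\dot\Om\w\bar\Om=0$, the variation of $\langle\CL_X\Om,\Om\rangle$ is
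\[
\frac{-\dot\Om\w\CL_X\bar\Om+\CL_X\Om\w\dot{\bar\Om}}{\Om\w\bar\Om}=\frac\ii2\Imag\tr_\BC(AB)=\frac\ii4\tr(AJB).
\]
We conclude by \eqref{eq:alpha}.
\end{proof}

For the pairings $(\cdot,\cdot)$ and $\int_M\tr(AA')\,v\om^n$, the adjoint $D^*X$ is the symmetric part of $\frac12J\CL_XJ$. If $X$ is Hamiltonian, then $D^*X=\frac12J\CL_XJ$. The symbol $A\mapsto\nu\circ A$ of $D$ at a covector $\nu\neq0$ is onto, because a complex symmetric matrix can send a given nonzero vector to any vector. Hence $DD^*$ is elliptic.

\begin{lem}\label{l:F}
The functional $\F_{v,w}$ does not depend on $J\in\CJ^\T$, and
\begin{equation}\label{eq:key}
\F_{v,w}(f)=\int_Mf\,\bigl(\Scal_v(J)-w\bigr)\om^n+\int_Mf_{ij}G^J_{ij}\,v\om^n .
\end{equation}
\end{lem}

\begin{proof}
Expanding \eqref{eq:F} gives
\[
\F_{v,w}(f)=\int_M\bigl(fv\Scal(J)-(fv)_i\,\Delta_Jm^i-fw\bigr)\om^n .
\]
Replacing $J$ by $J'$ changes the integrand by the exact form $n\,\dd\bigl(fv\,\beta(J,J')\bigr)\w\om^{n-1}$. For \eqref{eq:key}, use \eqref{eq:scalv} and the identities
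\[
-\int_Mf\Delta_Jv\,\om^n=\int_Mf_iv_jG^J_{ij}\,\om^n,\qquad
\int_Mf_{ij}G^J_{ij}\,v\om^n=-\int_Mf_i\bigl(v\Delta_Jm^i+v_jG^J_{ij}\bigr)\om^n .\qedhere
\]
\end{proof}

\subsection{Useful facts on torus actions}
Let $M^\circ$ be the open set where $\T$ acts freely. Its complement is a finite union of symplectic submanifolds of codimension at least two, so $M^\circ$ is connected and has full measure. Let $\Pol^\circ$ be the interior of $\Pol$, and let $\mu=m_*\om^n$.

We use the following standard results \cite{Ati82,GS82,GS84,Sja98}. The fibres of $m$ are connected. An orbit with stabilizer $\T_0$ has a neighbourhood equivariantly symplectomorphic to a neighbourhood of the zero section in $\T\times_{\T_0}(\ft_0^\perp\times\BC^k)$, where $\T_0$ acts diagonally on $\BC^k$. Write $\ft=\ft_0\oplus\ft_1$, extend the weights $a_j$ by zero on $\ft_1$, and put $y_j=|z_j|^2/2$. On this neighbourhood, $m$ is given by an affine map
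\[
L(q,y)=x_*+q+\sum_jy_ja_j,\qquad (q,y)\in Q:=\ft_0^\perp\times\BR^k_{\geq0},
\]
and $\om^n$ pushes forward to a multiple of Lebesgue measure on $Q$. Finally, $\Pol\subset L(Q)$.

Fix $J_0\in\CJ^\T$ and $x_0\in\Pol^\circ$. Write $G=G^{J_0}$ and $x_t=x_0+t(x-x_0)$.

\begin{lem}\label{l:torus}
Assume that $\T$ is nontrivial.
\begin{enumerate}
\item The map $m:M^\circ\to\Pol^\circ$ is a surjective submersion. Its fibres over regular values of $m:M\to\ft^\vee$ are connected.
\item The measure $\mu$ has a positive continuous density on $\Pol^\circ$. The matrix-valued measure $m_*(G\,v\om^n)$ has a bounded continuous density $H$ on $\Pol^\circ$. If invariant cutoff functions $\psi\in C_c^\infty(M^\circ)$ increase to $1$, then the densities of $m_*(\psi G\,v\om^n)$ increase to $H$ at every point of $\Pol^\circ$.
\item There is a constant $C$ such that $H(x)\leq C\,H(x_t)$ for all $x\in\Pol^\circ$ and all $t\leq1$ close to $1$.
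\end{enumerate}
\end{lem}

\begin{proof}
For $x\in\Pol^\circ$, the slice $L^{-1}(x)$ meets the interior of $Q$, so it meets $\partial Q$ in a set which is null in the slice. Points with all $y_j>0$ lie in $M^\circ$, as the action is effective. Taking the model centred at a point of $m^{-1}(x)$, we see that $x\in m(M^\circ)$. The map $m$ is a submersion wherever the action is locally free. The same holds for its restriction to the fixed set of a finite subgroup. So these fixed sets have codimension at least two in a regular fibre, and (i) follows.

By a partition of unity, each density in (ii) is a finite sum of integrals over slices $L^{-1}(x)\cap Q$ of continuous functions with compact support. Thus (ii) follows from dominated and monotone convergence.

On compact subsets of a model, $G(\xi,\xi)$ is comparable to $|\xi'|^2+\sum_jy_ja_j(\xi)^2$, where $\xi'$ is the component of $\xi$ in $\ft_1$. Choose $c_0\in Q$ with $L(c_0)=x_0$. The contraction $c\mapsto c_0+t(c-c_0)$ of $Q$ sends the slice over $x$ into the slice over $x_t$. It multiplies the measure on slices by a fixed power of $t$, and it sends $y_j$ to a number at least $ty_j$. For $t$ close to $1$, it maps the support of our partition function into a slightly larger compact part of the model. So the contribution of each model to $H(x)$ is at most $C\,H(x_t)$.
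\end{proof}

\section{Corrugations and exact solutions}\label{s:corr}
Fix $J_0\in\CJ^\T$ and $p>2n$. All norms are taken with respect to $g_{J_0}$, and $\nabla$ is its Levi-Civita connection. Let $D$ be the operator of Lemma~\ref{l:var} at $J_0$. The invariant vector fields in $\ker D^*$ form a finite-dimensional space $\CN$, which contains $\ft$.

Let $\CB$ be the space of smooth invariant one-forms which have compact support in $M^\circ$ and vanish on the orbits. If $\T$ is trivial, $\CB$ contains every one-form. The main technical result of the article is the following.

\begin{thm}\label{t:exact}
Let $\CZ$ be a vector space of smooth invariant one-forms orthogonal to $\ft$. Assume that
\begin{equation}\label{eq:hyp}
X\in\CN\ \text{ and }\ (b,X)=0\ \text{ for all }b\in\CB+\CZ\quad\Longrightarrow\quad X\in\ft .
\end{equation}
For every $\eta>0$ there is $\varepsilon>0$ with the following property. Let $\gamma$ be a smooth invariant one-form, orthogonal to $\ft$, whose $L^p$-distance to $\CB$ is less than $\varepsilon$. Then there are $J_1,\dots,J_N\in\CJ^\T$ such that
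\[
\|J_N-J_0\|_{C^0}<\eta\qquad\text{and}\qquad\sum_{k=1}^N\beta_v(J_{k-1},J_k)-\gamma\in\CZ .
\]
\end{thm}

There is no restriction on the size of $\gamma$.

\subsection{Proof of Theorem~\ref{t:exact}}

\subsubsection{A single corrugation}
Let $U\subset M^\circ$ be an invariant open set carrying an invariant function $\theta$ with $\dd\theta\neq0$. Suppose that $U$ also carries an invariant nowhere vanishing one-form $\nu$, orthogonal to $\dd\theta$ and $\dd\theta\circ J_0$. Since $n\geq2$, such a $\nu$ exists after shrinking $U$ around any given orbit.

If $J$ is compatible and $|J-J_0|\leq\frac12$ in operator norm, then $\nu$ is not in the span of $\dd\theta$ and $\dd\theta\circ J$. Applying the Gram--Schmidt process for $J$ to $(\dd\theta)^{1,0}$ and $\nu^{1,0}$ gives a unit $(1,0)$-form $\phi$ orthogonal to $(\dd\theta)^{1,0}$. It depends smoothly and pointwise on $J$.

For $s\in\BC$, define $J^s$ by keeping the $(1,0)$-forms orthogonal to $\phi$ and replacing $\phi$ by
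\[
\phi'=c\,\phi+s\,\bar\phi,\qquad c=\sqrt{1+|s|^2}.
\]
As $\phi'\w\bar\phi'=\phi\w\bar\phi$, the structure $J^s$ is compatible with $\om$. The form $(\dd\theta)^{1,0}$ is kept, so
\begin{equation}\label{eq:kernel}
\dd\theta\circ J^s=\dd\theta\circ J\qquad\text{for all }s .
\end{equation}

Let $\chi\in C_c^\infty(U)$ and $u\in C^\infty(U)$ be real and invariant. For $\lambda\geq1$, we take for $s$ the function
\begin{equation}\label{eq:s}
s=\lambda^{-1/2}\chi\Bigl(\cos\lambda\theta-\frac\ii2\,u\sin\lambda\theta\Bigr).
\end{equation}

\begin{claim}\label{cl:one}
We have $|J^s-J|\leq C\lambda^{-1/2}$ and
\[
\beta_v(J,J^s)=\chi^2u\,\dd\theta+R_0(J)+R_1(J)\cdot\nabla J,\qquad |R_0|+|R_1|\leq C\lambda^{-1/2}.
\]
Here $R_0$ and $R_1$ are smooth functions of the point of $M$ and of the value of $J$ at that point. The constant $C$ is independent of $J$ and $\lambda$, and depends on $u$ only through its $C^1$-norm on the support of $\chi$.
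\end{claim}

\begin{proof}
Complete $\phi$ locally to a unitary coframe depending smoothly on the point and on $J$, and let $\Om$ be the corresponding unit form. Replacing $\phi$ by $\phi'$ gives a unit form $\Om'$ with $\langle\Om',\Om\rangle=c>0$. For a coordinate vector field $X$, formula \eqref{eq:alpha} gives
\[
\beta_v(J,J^s)(X)=2\Imag\bigl(\langle\CL_X\Om',\Om'\rangle-\langle\CL_X\Om,\Om\rangle\bigr)+\dv_v\bigl((J^s-J)X\bigr).
\]
The right-hand side is smooth in the point, $J$ and $s$, and affine in $(\nabla J,\dd s)$. It vanishes when $s=0$ and $\dd s=0$. So in the terms not containing $\dd s$, the coefficients are $O(|s|)=O(\lambda^{-1/2})$.

We now compute the terms containing $\dd s$. We have $\phi=c\phi'-s\bar\phi'$ and $\bar\phi=c\bar\phi'-\bar s\phi'$. Hence the coefficient of $\phi'$ in $(Xc)\phi+(Xs)\bar\phi$ is $c\,Xc-\bar s\,Xs$. Writing $s=s_1+\ii s_2$, the terms in question are therefore
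\begin{equation}\label{eq:ds}
-2\Imag(\bar s\,Xs)+\sum_{a=1,2}\dd s_a\Bigl(\frac{\partial J^s}{\partial s_a}X\Bigr).
\end{equation}
By \eqref{eq:s},
\[
\dd s=-\lambda^{1/2}\chi\Bigl(\sin\lambda\theta+\frac\ii2\,u\cos\lambda\theta\Bigr)\dd\theta+O(\lambda^{-1/2}).
\]
The leading part is a multiple of $\dd\theta$, so by \eqref{eq:kernel} it contributes nothing to the sum in \eqref{eq:ds}. It contributes exactly $\chi^2u\,(\cos^2\lambda\theta+\sin^2\lambda\theta)\,\dd\theta(X)$ to the first term of \eqref{eq:ds}. The remaining part contributes $O(\lambda^{-1/2})$.
\end{proof}

\subsubsection{Superposition}

\begin{lem}\label{l:many}
Let $b_0,\dots,b_d\in\CB$, and set $b_\tau=b_0+\sum_{a\geq1}\tau_ab_a$ for $\tau\in\BR^d$ with $|\tau|\leq1$. For every $\varepsilon'>0$ there are smooth equivariant pointwise maps $(J,\tau)\mapsto J^{(k)}$, for $0\leq k\leq N$, defined for $|J-J_0|\leq\frac14$, such that $J^{(0)}=J$, $|J^{(N)}-J|\leq\varepsilon'$ and
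\[
\sum_{k=1}^N\beta_v(J^{(k-1)},J^{(k)})=b_\tau+R_0(J,\tau)+R_1(J,\tau)\cdot\nabla J,\qquad|R_0|+|R_1|\leq\varepsilon'.
\]
Again $R_0$ and $R_1$ are smooth pointwise functions.
\end{lem}

\begin{proof}
Use local coordinates on the manifold $M^\circ/\T$ and a partition of unity by squares. This gives $b_\tau=\sum_{k=1}^N\chi_k^2u_{k,\tau}\,\dd\theta_k$, where each term is as in Claim~\ref{cl:one} and $u_{k,\tau}$ is affine in $\tau$. Let $J^{(k)}$ be the corrugation of $J^{(k-1)}$ associated with the $k$-th term and a frequency $\lambda_k$.

By the chain rule, $\nabla J^{(k-1)}$ is affine in $\nabla J$, with coefficients bounded in terms of $\lambda_1,\dots,\lambda_{k-1}$. By Claim~\ref{cl:one}, we can therefore choose $\lambda_1,\lambda_2,\dots$ in turn so that each step contributes at most $\min(\varepsilon',\frac14)/N$ to each error.
\end{proof}

\subsubsection{Conclusion}
Let $d=\dim\CN/\ft$. By \eqref{eq:hyp}, there are $b_a\in\CB$ and $\zeta_a\in\CZ$, for $1\leq a\leq d$, such that the forms $b_a+\zeta_a$ give a basis of the dual of $\CN/\ft$. Let $E$ be the space of invariant vector fields of class $W^{2,p}$ that are $L^2$-orthogonal to $\CN$. Let $E'$ be the space of invariant one-forms of class $L^p$ that are orthogonal to $\ft$. Since $DD^*$ is elliptic, self-adjoint and equivariant, the map
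\[
\mathbf{L}:E\times\BR^d\to E',\qquad\mathbf{L}(X,\tau)=DD^*X+\sum_a\tau_a(b_a+\zeta_a),
\]
is an isomorphism.

For $X\in E$, set $J_X=J_0\exp(-J_0D^*X)$. This is a compatible invariant structure of class $W^{1,p}$, equal to $J_0+D^*X$ to first order. Recall that $W^{2,p}\subset C^1$ and that $\beta_v$ is affine in first derivatives. So, for small $X$,
\[
\beta_v(J_0,J_X)=DD^*X+\mathbf{Q}(X),\qquad\|\mathbf{Q}(X)\|_{L^p}\leq C\|X\|_{W^{2,p}}^2 .
\]

Let $B_\sigma$ be the closed ball of radius $\sigma\leq1$ in $E\times\BR^d$. We choose $\sigma$ so small that the following hold on $B_\sigma$:
\begin{itemize}
\item $|J_X-J_0|\leq\min(\frac14,\frac\eta2)$;
\item $\|\mathbf{L}^{-1}\|\,\|\mathbf{Q}(X)\|_{L^p}\leq\sigma/3$;
\item the coefficients of $\nabla^2X$ in $\mathbf{Q}(X)$ are small compared with the ellipticity constant of $DD^*$.
\end{itemize}
Set $\varepsilon=\sigma/(3\|\mathbf{L}^{-1}\|)$. These choices do not involve $\gamma$.

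Now write $\gamma=b_0+\gamma'$ with $b_0\in\CB$ and $\|\gamma'\|_{L^p}<\varepsilon$. Apply Lemma~\ref{l:many} to $b_0,\dots,b_d$, with $\varepsilon'$ to be chosen. We want to solve
\begin{equation}\label{eq:main}
\beta_v(J_0,J_X)+\sum_{k=1}^N\beta_v\bigl(J_X^{(k-1)},J_X^{(k)}\bigr)+\sum_a\tau_a\zeta_a=\gamma .
\end{equation}
Put $\mathbf{R}(X,\tau)=R_0(J_X,\tau)+R_1(J_X,\tau)\cdot\nabla J_X$. Then \eqref{eq:main} reads
\[
\mathbf{L}(X,\tau)=\gamma'-\mathbf{Q}(X)-\mathbf{R}(X,\tau).
\]
The right-hand side belongs to $E'$ by Lemma~\ref{l:var}(i), which extends to structures of class $W^{1,p}$ by approximation. On $B_\sigma$ we have $\|\mathbf{R}\|_{L^p}\leq C\varepsilon'$. So for small $\varepsilon'$, the map
\[
(X,\tau)\longmapsto\mathbf{L}^{-1}\bigl(\gamma'-\mathbf{Q}(X)-\mathbf{R}(X,\tau)\bigr)
\]
sends $B_\sigma$ to itself.

This map is continuous for the weak topology of $B_\sigma$, which is compact and metrizable. Indeed, weak convergence in $W^{2,p}$ implies convergence in $C^1$, and $\mathbf{Q}$ and $\mathbf{R}$ are affine in $\nabla^2X$ with coefficients depending continuously on $\tau$ and the one-jet of $X$. The Schauder--Tychonoff theorem gives a fixed point $(X,\tau)$.

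For this value of $\tau$, equation \eqref{eq:main} is a quasilinear second order system for $X$ with smooth coefficients. Its principal coefficients differ from those of $DD^*$ by $O(\sigma+\varepsilon')$, so it is elliptic if $\varepsilon'$ is small. As $X\in W^{2,p}\subset C^{1,1-2n/p}$, these coefficients are H\"older continuous. Schauder theory for elliptic systems \cite{Mor66} and bootstrapping show that $X$ is smooth. If also $\varepsilon'<\eta/2$, the structures $J_X,J_X^{(1)},\dots,J_X^{(N)}$ have the required properties. \qed

\subsection{Prescribing the Chern--Ricci form}

\begin{proof}[Proof of Theorem~\ref{t:A}]
Let $J_0\in\CJ$ and $\eta>0$, and write $\rho-\Ric(J_0)=\dd\gamma$. Apply Theorem~\ref{t:exact} with $\T$ trivial, $v=1$ and $\CZ=0$. Here $\CB$ is the space of all one-forms, so \eqref{eq:hyp} holds and $\gamma\in\CB$. By \eqref{eq:ric}, $\Ric(J_N)=\Ric(J_0)+\dd\gamma=\rho$.
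\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:B}]
Let $\bar S$ be the average of $\Scal(J_0)$, and solve $\Delta_{J_0}h=\bar S-\Scal(J_0)$. By \eqref{eq:Lambda}, the form $\rho=\Ric(J_0)+\dd\dc_{J_0}h$ has $\tr_\om\rho=\bar S$. Apply Theorem~\ref{t:A} to this form. For the second statement, apply it to $\kappa\om$.
\end{proof}

The same argument shows that every smooth function with average $\bar S$ is a Hermitian scalar curvature. In particular, Theorem~\ref{t:C} holds when $\T$ is trivial.

\section{The weighted correspondence}\label{s:ytd}
From now on, $r=\dim\T\geq1$. For an invariant function $e\in L^p(M)$, let $\bar e\in L^p(\mu)$ be its average over the fibres of $m$, defined by $m_*(e\,\om^n)=\bar e\,\mu$.

\subsection{An open mapping property}

\begin{prop}\label{p:open}
For every $J_0\in\CJ^\T$ and $\eta>0$ there is $\varepsilon>0$ with the following property. Let $e$ be a smooth invariant function such that $\int_Me\,\ell\,\om^n=0$ for all affine $\ell$, and $\|\bar e\|_{L^p(\mu)}<\varepsilon$. Then there is $J\in\CJ^\T$ with
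\[
\Scal_v(J)=\Scal_v(J_0)+e\qquad\text{and}\qquad\|J-J_0\|_{C^0}<\eta .
\]
\end{prop}

\begin{proof}
Let $\CZ$ be the space of smooth invariant one-forms $\zeta$ with $\Lambda_v\zeta=0$. By \eqref{eq:Lambda}, these forms are orthogonal to all Hamiltonian vector fields, in particular to $\ft$.

\smallskip
\noindent\textbf{Step 1: condition \eqref{eq:hyp} holds.}
Let $X\in\CN$ be orthogonal to $\CB+\CZ$, and write $g=g_{J_0}$. By \eqref{eq:Lambda}, we can find an invariant function $h$ with $\Lambda_v\dc_{J_0}h=\Lambda_v\,g(X,\cdot)$. As $\dc_{J_0}h=g(X_h,\cdot)$, the form $g(X-X_h,\cdot)$ lies in $\CZ$. It is orthogonal to both $X$ and $X_h$, so $X=X_h$. Then $D^*X=0$ gives $\CL_XJ_0=0$.

Since $X$ is orthogonal to $\CB$, it is tangent to the orbits in $M^\circ$. So locally on $M^\circ$ we have $h=f(m)$ and $X=f_i\,\xi_i$. Therefore
\[
0=(\CL_XJ_0)(J_0\xi_k)=-f_{ij}G_{jk}\,J_0\xi_i ,
\]
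and $f_{ij}=0$. As $M^\circ$ is connected and dense, $X\in\ft$.

\smallskip
\noindent\textbf{Step 2: $e-\bar e\circ m$ lies in the $L^p$-closure of $\Lambda_v\CB$.}
Let $p'$ be the conjugate exponent, and let $h\in L^{p'}(M)$ be an invariant function which annihilates $\Lambda_v\CB$. Testing against $\Lambda_v(u\,\dd\theta)$, with $u$ and $\theta$ invariant, shows that $X_\theta h=0$ on $M^\circ$ in the sense of distributions. The vector fields $X_\theta$ span $\ker\dd m$ on $M^\circ$. By Lemma~\ref{l:torus}(i), $h$ is then a function of $m$ over the regular values, whose preimage has full measure. So $h$ annihilates $e-\bar e\circ m$, and the Hahn--Banach theorem applies.

\smallskip
\noindent\textbf{Step 3: conclusion.}
By Step 2, there is $b\in\CB$ with $\|e-\Lambda_vb\|_{L^p}<2\varepsilon$. The function $e-\Lambda_vb$ has integral zero, so it equals $\Lambda_v\dc_{J_0}h$ for a smooth invariant $h$ with $\|\dd h\|_{L^p}\leq C\varepsilon$. The form $\gamma=b+\dc_{J_0}h$ satisfies $\Lambda_v\gamma=e$, and it is within $C\varepsilon$ of $\CB$. By \eqref{eq:Lambda}, $(\gamma,\xi_i)=-\int_Mm^ie\,\om^n=0$. If $\varepsilon$ is small, Theorem~\ref{t:exact} applies. Lemma~\ref{l:var}(ii) then gives $\Scal_v(J_N)-\Scal_v(J_0)=\Lambda_v\gamma=e$.
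\end{proof}

\subsection{Existence implies stability}
Suppose that $\Scal_v(J_0)=w$. By Proposition~\ref{p:open}, there is $\delta>0$ with the following property: if $e$ is smooth, invariant and orthogonal to the affine functions, and $|e|\leq2$, then $\Scal_v(J)=w+\delta e$ for some $J\in\CJ^\T$. For convex $f$, identity \eqref{eq:key} applied to this $J$ yields
\[
\F_{v,w}(f)\geq\delta\int_Mf\,e\,\om^n .
\]
By approximation, this also holds for measurable invariant $e$ orthogonal to the affine functions with $|e|\leq1$. The supremum of $\int_Mfe\,\om^n$ over such $e$ is the $L^1$-distance from $f$ to the affine functions. This proves \eqref{eq:stable}.

\subsection{Stability implies existence}
Fix $J_0\in\CJ^\T$, let $G$ and $H$ be as in Lemma~\ref{l:torus}, and put $e_0=w-\Scal_v(J_0)$. If $f$ is convex on $\Pol^\circ$, its Hessian is a measure, and we set
\[
\|f\|_H=\int_{\Pol^\circ}H_{ij}\,f_{ij}(\dd x)\in[0,+\infty].
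\]
For smooth $f$, identity \eqref{eq:key} reads $\F_{v,w}(f)=\|f\|_H-\int f\,\bar e_0\,\dd\mu$.

Assume \eqref{eq:stable}. Applied to affine functions, it shows that they are orthogonal to $\bar e_0$. Since $\bar e_0$ is bounded, \eqref{eq:stable} then gives $\int f\,\bar e_0\,\dd\mu\leq C\,\F_{v,w}(f)$ for smooth convex $f$. So, for some $\delta\in(0,1)$ and all such $f$, we have $\F_{v,w}(f)\geq\delta\|f\|_H$, that is,
\begin{equation}\label{eq:margin}
\int f\,\bar e_0\,\dd\mu\leq(1-\delta)\|f\|_H .
\end{equation}
Only \eqref{eq:margin} is used in the rest of the proof.

\subsubsection{Nonsmooth convex functions}

\begin{lem}\label{l:approx}
Inequality \eqref{eq:margin} holds for every convex function $f$ on $\Pol^\circ$ which belongs to $L^1(\mu)$.
\end{lem}

\begin{proof}
We may assume that $\|f\|_H<\infty$ and, after subtracting an affine function, that $f\geq f(x_0)=0$. For $t<1$, the function $f^t(x)=f(x_t)$ is convex near $\Pol$. Since $0\leq f^t\leq f$, it tends to $f$ in $L^1(\mu)$ as $t\to1$. With $\Pol_t=\{x_t:x\in\Pol^\circ\}$, we have
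\[
\|f^t\|_H=t^{2-r}\int_{\Pol_t}H_{ij}\Bigl(x_0+\frac{x-x_0}{t}\Bigr)f_{ij}(\dd x).
\]
By Lemma~\ref{l:torus}(ii),(iii) and dominated convergence, $\|f^t\|_H\to\|f\|_H$.

For all but countably many $t$, the Hessian of $f^t$ does not charge $\partial\Pol$. For such $t$, the mollifications of $f^t$ are smooth and convex on $\Pol$, and they converge uniformly to $f^t$. Their seminorms converge to $\|f^t\|_H$, because $H$ is bounded and continuous on $\Pol^\circ$. So \eqref{eq:margin} passes to the limit.
\end{proof}

\subsubsection{Changing the lengths of the orbits}
Let $J\in\CJ^\T$. Let $K=(K_{ij})$ be a smooth invariant symmetric matrix with compact support in $M^\circ$, such that $G':=G^J+K$ is positive definite on $M^\circ$. At a point of $M^\circ$, the spaces $\ft$ and $J\ft$ are complementary Lagrangian subspaces of a $J$-invariant symplectic subspace. Let $(Y_j)$ be the basis of $J\ft$ with $\om(\xi_i,Y_j)=\delta_{ij}$. Define $J[K]$ to be $J$ on the $\om$-orthogonal complement of $\ft\oplus J\ft$, and by
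\[
J[K]\,\xi_i=G'_{ij}Y_j,\qquad J[K]\,Y_i=-(G'^{-1})_{ij}\,\xi_j
\]
on $\ft\oplus J\ft$. Then $J[K]=J$ wherever $K=0$. So $J[K]\in\CJ^\T$, and $G^{J[K]}=G^J+K$.

The measure $m_*(K\,v\om^n)$ has a smooth density $k$ with compact support in $\Pol^\circ$. Let $a(K)$ be the fibre average of $\Scal_v(J[K])-\Scal_v(J)$. Comparing \eqref{eq:key} for $J$ and $J[K]$, for all smooth $f$, gives
\begin{equation}\label{eq:aK}
a(K)\,\mu=-\partial_i\partial_jk_{ij}\,\dd x .
\end{equation}
In particular, $a(K)$ depends linearly on $K$ and does not depend on $J$.

Let $\CK$ be the convex set of those $K$ for which $K\geq-(1-\delta)G$.

\begin{lem}\label{l:HB}
The function $\bar e_0$ lies in the closure of $a(\CK)$ in $L^p(\mu)$.
\end{lem}

\begin{proof}
Otherwise, the Hahn--Banach theorem gives $f\in L^{p'}(\mu)$ with
\begin{equation}\label{eq:sep}
\int f\,\bar e_0\,\dd\mu>\sup_{K\in\CK}\Bigl(-\int_{\Pol^\circ}f\,\partial_i\partial_jk_{ij}\,\dd x\Bigr).
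\end{equation}
By Lemma~\ref{l:torus}(ii), $f$ is locally integrable on $\Pol^\circ$.

By Lemma~\ref{l:torus}(i), the product of a nonnegative function in $C_c^\infty(\Pol^\circ)$ and a constant nonnegative matrix is the density $k$ of some $K\geq0$. All positive multiples of this $K$ lie in $\CK$. The supremum in \eqref{eq:sep} is finite, so the distributional Hessian of $f$ is nonnegative, and $f$ is convex.

Next take $K=-(1-\delta)\psi G$, with $\psi$ increasing to $1$ on $M^\circ$. By Lemma~\ref{l:torus}(ii), the supremum is at least $(1-\delta)\|f\|_H$. So \eqref{eq:sep} contradicts Lemma~\ref{l:approx}.
\end{proof}

\subsubsection{Conclusion}
Choose $\eta>0$ so small that $\|J-J_0\|_{C^0}<\eta$ implies $G^J\geq(1-\frac\delta2)G$. Let $\varepsilon$ be given by Proposition~\ref{p:open} for $J_0$ and $\eta$. By Lemma~\ref{l:HB}, there is $K\in\CK$ with $\|\bar e_0-a(K)\|_{L^p(\mu)}<\varepsilon$.

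The smooth function $e=w-\Scal_v(J_0[K])$ has fibre average $\bar e_0-a(K)$, which is orthogonal to the affine functions. Proposition~\ref{p:open} provides $J_1\in\CJ^\T$ with
\[
\Scal_v(J_1)=\Scal_v(J_0)+e\qquad\text{and}\qquad G^{J_1}+K\geq\tfrac\delta2\,G .
\]
So $J_2=J_1[K]$ is defined. As $a(K)$ does not depend on the structure, the fibre average of $w-\Scal_v(J_2)$ is
\[
\bar e_0-\bar e-a(K)=0 .
\]
We can therefore apply Proposition~\ref{p:open} a second time, to $J_2$ and the function $w-\Scal_v(J_2)$. This gives $J\in\CJ^\T$ with $\Scal_v(J)=w$, and proves Theorem~\ref{t:C}. \qed

\section{Geometric applications}\label{s:app}

\subsection{Circle actions}
Let $\T$ be a circle and $\Pol=[x_-,x_+]$. Assume that $\F_{v,w}$ vanishes on affine functions, as it must if a solution exists. By \eqref{eq:key}, we have $\F_{v,w}(f)=\int_\Pol f''F\,\dd x$, where
\[
F(x)=H(x)-\int_M(m-x)_+\,e_0\,\om^n .
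\]
The function $F$ is continuous on $\Pol^\circ$ and does not depend on $J_0$.

\begin{cor}\label{c:circle}
There exists $J\in\CJ^\T$ with $\Scal_v(J)=w(m)$ if and only if $F>0$ on $(x_-,x_+)$.
\end{cor}

\begin{proof}
If $J_0$ is a solution, then $F=H>0$. Conversely, suppose that $F>0$. Integration by parts gives
\[
H(x)=-\int_{\{m>x\}}(\dv_v\nabla m)\,v\om^n .
\]
As $m$ is a Morse--Bott function, $\dv_v\nabla m<0$ on its maximum set. Hence $H(x)\geq c\,\mu([x,x_+])$ near $x_+$, for some $c>0$. On the other hand, $|F(x)-H(x)|\leq C(x_+-x)\,\mu([x,x_+])$. So $F/H\to1$ at $x_+$. The same holds at $x_-$, since $(m-x)_+$ and $(x-m)_+$ differ by an affine function. Thus $F\geq\delta H$ for some $\delta\in(0,1)$, which gives \eqref{eq:margin}.
\end{proof}

\subsection{Application to K-contact manifolds}
Let $N$ be a compact connected manifold of dimension $2n+1\geq5$, with a contact form $\vartheta$ whose Reeb field generates a free circle action. Let $\widehat\T$ be a torus containing this circle, which acts effectively and preserves $\vartheta$. The quotient $M$ has a symplectic form $\om$ which pulls back to $\dd\vartheta$, and an effective Hamiltonian action of $\T=\widehat\T/\mathbb{S}^1$. The formula $\vartheta(\xi)=\ell(m)$ identifies the Lie algebra of $\widehat\T$ with the affine functions on $\Pol$.

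If $\ell>0$, then $\xi$ is the Reeb field of $\vartheta_\ell=\vartheta/\ell$. Lifting $J\in\CJ^\T$ to $\ker\vartheta$ gives a $\widehat\T$-invariant K-contact structure $(\vartheta_\ell,J)$. All $\widehat\T$-invariant K-contact structures with contact form $\vartheta_\ell$ arise in this way. Let $S_\ell(J)$ be the Hermitian scalar curvature of the transverse almost K\"ahler structure $(\dd\vartheta_\ell,J)$. The structure is \emph{extremal} (relative to $\widehat\T$) if $S_\ell(J)$ is the Hamiltonian of an element of the Lie algebra of $\widehat\T$, that is, if $S_\ell(J)=\ell'/\ell$ for an affine function $\ell'$.

\begin{lem}\label{l:contact}
With $v=\ell^{-n-1}$, we have $S_\ell(J)=\ell^{n+2}\Scal_v(J)$ for all $J\in\CJ^\T$.
\end{lem}

\begin{proof}
Wherever $J$ is integrable, this is the local transformation law for the Tanaka--Webster scalar curvature; see \cite{AC21}. By the local normal form, every orbit in $M^\circ$ has a neighbourhood on which some element of $\CJ^\T$ is integrable. As $\CJ^\T$ is connected, it suffices to show that the difference of the two sides does not depend on $J$.

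Let $h$ be an invariant function, and let $Z$ be the contact vector field with $\vartheta_\ell(Z)=h$. It projects to the Hamiltonian field of $h$ on the local leaf spaces of $\xi$, and to $X_{\ell h}$ on $M$. Lemma~\ref{l:var} is local, so it applies with weight $1$ on these leaf spaces. For an invariant variation $A$ of $J$, it gives
\[
\int_Nh\,\dot S_\ell\;\vartheta_\ell\w(\dd\vartheta_\ell)^n=-\frac12\int_N\tr(AJ\CL_ZJ)\;\vartheta_\ell\w(\dd\vartheta_\ell)^n .
\]
We have $\vartheta_\ell\w(\dd\vartheta_\ell)^n=v\,\vartheta\w\om^n$. Integrating over the circle fibres and applying Lemma~\ref{l:var} on $M$, we obtain
\[
\int_Mh\,\dot S_\ell\,v\om^n=-\frac12\int_M\tr(AJ\CL_{X_{\ell h}}J)\,v\om^n=\int_M\ell h\,\dot{\Scal}_v\,\om^n .
\]
Since $h$ is arbitrary, $v\dot S_\ell=\ell\,\dot{\Scal}_v$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:D}]
By Lemma~\ref{l:contact}, the structure $(\vartheta_\ell,J)$ is extremal if and only if $\Scal_v(J)=\ell'\ell^{-n-3}$ for some affine $\ell'$. Applying \eqref{eq:key} to affine functions shows that $\ell'=\ell^{\mathrm{ext}}$. The result is now Theorem~\ref{t:C}.
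\end{proof}

Taking $\widehat\T=\mathbb{S}^1$, we see in particular that every compact regular contact manifold of dimension at least five carries a K-contact structure of constant transverse Hermitian scalar curvature.

\end{document}
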